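\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\cf{cf}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\res{res}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\spe{sp}
\DeclareMathOperator\ch{ch}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{rmk}{Remark}

\newcommand\g{\mathfrak g}
\renewcommand\P{\mathfrak P}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\bA{\mathbb A}
\newcommand\bB{\mathbb B}
\newcommand\bL{\mathbb L}
\newcommand\bU{\mathbb U}
\newcommand\bV{\mathbb V}
\newcommand\cH{\mathcal H}
\newcommand\cE{\mathcal E}
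\newcommand\Qt{\widetilde Q}
\newcommand\Gt{\widetilde\Gamma}
\newcommand\vac{\mathbf 1}

\title[Affine vertex algebras from equivariant (co)homology]{Higher level affine vertex algebras from equivariant (co)homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be any simple Lie algebra and $\ell$ any positive integer. We show that the simple affine vertex algebra $L_\ell(\g)$ is the direct limit of the ordinary cohomology of a family of projective varieties, with vertex operators given by equivariant localization. For $\g=\mathfrak{sl}_2$ these are the singular spin-$\frac\ell2$ varieties of Bykov and Zinn-Justin, and the limit is that of an infinite chain. For $\ell=1$ and simply laced $\g$ they are smooth, and one recovers the Frenkel--Kac construction in Joyce's geometric form. Varieties with mixed spins give modules, and every irreducible integrable highest weight module of level $\ell$ is a direct summand of one of them.
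\end{abstract}

\maketitle

\section{Introduction}
Nakajima \cite{Nak} realized representations of symmetric Kac--Moody algebras in the homology of quiver varieties, and Maulik and Okounkov \cite{MO} obtained $R$-matrices from the same varieties by localizing along the direct sum map. For $\mathfrak{sl}_2$ this gives the spin-$\frac12$ chain. Following Nekrasov and Shatashvili \cite{NS}, Bykov and Zinn-Justin \cite{BZJ} reached spin $\frac\ell2$ by adding a matrix $\Phi$ with $\Phi^\ell=0$. The resulting varieties are singular, and the $R$-matrix is read off from the coefficients of Borel--Moore classes at the fixed points. Later work replaced homology by vanishing cycles \cite{VV,YZ,COZZ}. In rank one these reduce to the ordinary homology of the projective varieties $\P(k,n,\ell)$ of \cite{BZJ}, which is therefore the state space of a chain of $n$ spins \cite{YZ}.

An infinite chain of spins $\frac\ell2$ has a larger symmetry, the affine Lie algebra at level $\ell$; see \cite{FL,FF} for algebraic forms of this statement. One would like to obtain this symmetry, with its operator product expansion, from the geometry. At level one this is done by Joyce's vertex algebra on the homology of a moduli stack \cite{Joyce,GJT}. For a Dynkin quiver it is the lattice vertex algebra of Frenkel and Kac \cite{FK}. However, a variety of quiver representations with homogeneous relations is contractible, so its homology does not see its singularities, and one obtains lattice vertex algebras or their principal subalgebras \cite{BLM,DM,LM}. Versions for preprojective and critical Hall algebras \cite{Liu,JKL} lead to the Drinfeld coproduct. Level $\ell$ modules do occur in the top homology of affine quiver varieties \cite{Nak}, but for simply laced $\g$ and without a state-field map. We know of no construction of this kind for the vertex algebra $L_\ell(\g)$ with general $\ell$ and $\g$.

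This paper gives one. We use Grassmannians of submodules of injective modules over the algebras of Geiss, Leclerc and Schr\"oer \cite{GLS}; for $\mathfrak{sl}_2$ they are the $\P(k,n,\ell)$. Theorem~\ref{thm:main} states that
\[
L_\ell(\g)\ \cong\ \varinjlim H^*(\P),
\]
the limit being taken along Gysin maps. The state-field map is the inverse of the pushforward from a torus fixed locus, up to an explicit Euler class. As in \cite{BZJ}, no virtual classes or vanishing cycles are used, and the level is recorded by the singularities. The theorem applies to more general quivers, including all symmetric Kac--Moody types at all levels.

The algebraic side of the proof uses the functional model of Feigin and Stoyanovsky \cite{FS} and Georgiev's argument with tensor powers of level one modules \cite{Geo}, which was extended to all types by Butorac, Ko\v zi\'c and Primc (see \cite{BKP}). The quasi-particles of these papers turn out to be the Jordan blocks of $\Phi$. Throughout, we set to zero the equivariant parameter $\varphi$ of \cite{BZJ} that scales $\Phi$. We expect that restoring it gives level $\ell$ modules of the Yangian double, but we do not prove this.

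In section~\ref{sec:FK} we recall lattice vertex algebras and locate $L_\ell(\g)$ inside one. In section~\ref{sec:AG} we define the varieties and the vertex operators, and state Theorem~\ref{thm:main}. Section~\ref{sec:calc} begins with the example of spin $1$ and then proves the theorem. The main step is Prop.~\ref{prop:jordan}: every homology class of the singular variety is the limit of a tautological class on a smoothing. Section~\ref{sec:mixed} treats modules, and Appendix~\ref{app} shows that all irreducible ones occur.

\section{Frenkel--Kac approach}\label{sec:FK}
\subsection{The data}
Let $\Gamma$ be a finite quiver without oriented cycles, with vertex set $I$. Fix positive integers $c_i$, $i\in I$, that are totally ordered by divisibility. For an arrow $a:i\to j$ put $c_a=\min(c_i,c_j)$.

The {\em main example}\/ is attached to a simple Lie algebra $\g$ and an integer $\ell\ge1$. Here $\Gamma$ has one arrow, of either orientation, for each pair of adjacent nodes of the Dynkin diagram. We set $c_i=\ell$ for long simple roots, and $c_i=2\ell$ for short ones ($3\ell$ in type $G_2$). If $\g$ is simply laced, all roots count as long.

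The {\em unfolded quiver}\/ $\Gt$ has vertices $p=(i,s)$, $1\le s\le c_i$, which we call {\em slots}\/ of colour $i$. It has one arrow $(i,s)\to(j,s')$ for each $a:i\to j$ with $\lceil sc_a/c_i\rceil=\lceil s'c_a/c_j\rceil$. Let $\Lambda$ be the lattice with basis $\alpha_p$, and set
\[
\chi(\beta,\beta')=\sum_p\beta_p\beta'_p-\sum_{p\to p'}\beta_p\beta'_{p'},\qquad
(\beta,\beta')=\chi(\beta,\beta')+\chi(\beta',\beta).
\]

\subsection{The lattice vertex algebra}
Let $\bV=\bigoplus_{\beta\in\Lambda}\bV_\beta$ be the vertex algebra of the even lattice $\Lambda$, with cocycle $(-1)^{\chi}$ \cite[Ch.~5]{Kac}. Thus $\bV_\beta=\CC[\alpha_p(-m)]_{m\ge1}\,e^\beta$. We identify its graded dual $\bV_\beta^*$ with a polynomial ring $\CC[P_{p,m}]$, by pairing with $\exp(\sum_{p,m}\alpha_p(-m)P_{p,m}/m)e^\beta$. For $\psi\in\bV^*_\beta$ and $\sum_r\beta_r=\beta$, the product formula for vertex operators reads
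\begin{equation}\label{eq:FK}
\Big\langle\psi,\ \prod_rY(e^{\beta_r},u_r)\vac\Big\rangle
=\psi(P)\prod_{r\ne r'}(u_{r'}-u_r)^{\chi(\beta_r,\beta_{r'})},
\qquad P_{p,m}=\sum_r(\beta_r)_p\,u_r^m .
\end{equation}
As usual, the left side is the expansion of the right side in $|u_1|>|u_2|>\cdots$, and we identify such correlation functions with rational functions.

\subsection{The diagonal currents}
Define
\[
e_i=\sum_se^{\alpha_{i,s}}\in\bV,\qquad f_i=-\sum_se^{-\alpha_{i,s}}\in\bV,\qquad h_i=\sum_s\alpha_{i,s}\in\Lambda ,
\]
and let $\bA\subset\bV$ be the vertex subalgebra generated by the $e_i$ and $f_i$. We write $e_i(z)=Y(e_i,z)=\sum_m e_i(m)z^{-m-1}$.

The numbers $\chi(\alpha_{i,s},h_j)$ and $\chi(h_j,\alpha_{i,s})$ do not depend on $s$. The first equals $\delta_{ij}-C_{ij}$, where $C_{ij}=\sum_{a:i\to j}c_j/c_a$ is a nilpotent matrix. Hence
\[
\iota_j=\sum_i(1+C+C^2+\cdots)_{ij}\,h_i
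\qquad\text{satisfies}\qquad\chi(\alpha_{i,s},\iota_j)=\delta_{ij}.
\]
Put $\eta_j=e^{-\iota_j}$ and $\eta_j(z)=Y(\eta_j,z)$.

\begin{lem}\label{lem:A}
The $e_i$ and $\eta_j$ generate $\bA$. In the main example, $\bA\cong L_\ell(\g)$.
\end{lem}
\begin{proof}
For a set $S$ of slots let $\alpha_S=\sum_{p\in S}\alpha_p$. By \eqref{eq:FK},
\begin{equation}\label{eq:power}
e_i(-1)^b\vac=b!\sum_Se^{\alpha_S},
\end{equation}
where $S$ runs over the sets of $b$ slots of colour $i$. The leading coefficient of $Y(e^\beta,z)e^{\beta'}$ is $\pm e^{\beta+\beta'}$. Taking $b=c_i$ in \eqref{eq:power} and in its analogue for $f_i$, we see that $\bA$ contains $e^{\pm h_i}$, hence $\eta_j$. Conversely, the subalgebra generated by the $e_i,\eta_j$ contains all $e^{h_i}$. It contains $e^{-h_j}$ because $\iota_j-h_j$ is a nonnegative combination of the $h_i$. The leading coefficient of $Y(e^{-h_j},z)\,e_j(-1)^{c_j-1}\vac$ is a nonzero multiple of $f_j$.

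In the main example, $\Gt$ consists of $\ell$ copies of the Dynkin quiver of a simply laced algebra $\g'$. Here $\g'=\g$ in types $ADE$, and $\g'$ has type $D_{n+1},A_{2n-1},E_6,D_4$ for $\g$ of type $B_n,C_n,F_4,G_2$. By \cite{FK}, $\bV=L_1(\g')^{\otimes\ell}$. The $e_i,f_i$ generate the diagonal copy of the folded subalgebra $\g\subset\g'$, whose currents have level $\ell$. So $\bA$ is an integrable highest weight module generated by the vacuum, and is therefore $L_\ell(\g)$.
\end{proof}

\section{Algebro-geometric construction}\label{sec:AG}
\subsection{The varieties}
Let $V=\bigoplus V_i$ and $W=\bigoplus W_i$ be $I$-graded complex vector spaces, with dimension vectors $k$ and $n$. For $\tau\in[0,1]$, let $X^\tau(k,n)$ be the set of tuples
\[
\Phi_i\in\End(V_i),\qquad B_a\in\Hom(V_i,V_j)\ \ (a:i\to j),\qquad\Qt_i\in\Hom(V_i,W_i)
\]
such that
\begin{equation}\label{eq:rel}
\Phi_i^{c_i}=\tau,\qquad\Phi_j^{c_j/c_a}B_a=B_a\Phi_i^{c_i/c_a}.
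\end{equation}
The group $G_k\times G_n=\prod GL(V_i)\times\prod GL(W_i)$ acts on it. We are interested in $\tau=0$, and then drop the superscript. The other fibers serve only in the proofs.

The pair $(\Phi,B)$ makes $V$ a module over the algebra $\cH^\tau$ defined by \eqref{eq:rel}; $\cH^0$ is an algebra of \cite{GLS}. Let $1_j$ be the idempotent at $j$, and $J_j^\tau=(1_j\cH^\tau)^*$ the injective module with $\Hom_{\cH^\tau}(V,J_j^\tau)=V_j^*$. Then $\Qt$ amounts to a homomorphism
\[
V\longrightarrow J^\tau(n)=\bigoplus_jJ_j^\tau\otimes W_j .
\]
Let $X(k,n)^s$ be the open set where it is injective. The quotient
\[
\P(k,n)=X(k,n)^s/G_k
\]
is the projective (possibly reducible) variety of submodules of $J(n)$ of dimension vector $k$. For one vertex and $c=\ell$ it is the variety $\P(k,n,\ell)$ of \cite{BZJ}.

Working up the chain of the $c_i$, enumerate the $c$-th roots of unity $\zeta_{c,s}$ so that $\zeta_{c,s}^{c/c'}=\zeta_{c',\lceil sc'/c\rceil}$ whenever $c'\mid c$ in the chain. Decomposing $V_i$ into the eigenspaces $V_{i,s}=\Ker(\Phi_i-\zeta_{c_i,s})$ then identifies $\cH^1$ with the path algebra of $\Gt$. The module $J^1_j$ is the sum of the indecomposable injectives at the slots of colour $j$, so its dimension vector is $\iota_j$.

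\begin{lem}\label{lem:J}
The $J_j^\tau$ form a continuous family with constant dimension vector $d^j\in\ZZ^I$. Each component $(J_j^\tau)_i$ is free over $R_i=\CC[\Phi_i]/(\Phi_i^{c_i}-\tau)$. For an $\cH^\tau$-module $V$, let $Z(V)$ be the vector space of off-diagonal blocks that make $V\oplus J_j^\tau$ an extension of $J_j^\tau$ by $V$. Then $\dim Z(V)$ depends only on $j$ and $k$.
\end{lem}
\begin{proof}
Let $R_a=\CC[t]/(t^{c_a}-\tau)$ map to $R_i$ by $t\mapsto\Phi_i^{c_i/c_a}$, for each end $i$ of $a$. Then $R_i$ is free over $R_a$, and $\cH^\tau$ is the tensor algebra over $R=\prod R_i$ of the bimodule $E=\bigoplus_{a:i\to i'}R_{i'}\otimes_{R_a}R_i$. So $1_j\cH^\tau1_i$ is a free right $R_i$-module with a finite basis of monomials independent of $\tau$. Its dual is free, since $R_i$ is a Frobenius algebra. This gives the first two claims.

Write $J=J_j^\tau$. Both $J$ and $E\otimes_RJ$ are projective over $R$, so the standard sequence
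\[
0\to\cH^\tau\otimes_RE\otimes_RJ\to\cH^\tau\otimes_RJ\to J\to0
\]
is a projective resolution. Thus
\[
\dim\Hom(J,V)-\dim\Ext^1(J,V)=\dim\Hom_R(J,V)-\dim\Hom_R(E\otimes_RJ,V)
\]
depends only on $j$ and $k$. Now use the exact sequence
\[
0\to\Hom(J,V)\to\textstyle\bigoplus_i\Hom_\CC(1_iJ,V_i)\to Z(V)\to\Ext^1(J,V)\to0.\qedhere
\]
\end{proof}

\subsection{Torus action, equivariant homology}
We use equivariant Borel--Moore homology \cite{EG} with complex coefficients. Set
\[
\bB(k,n)=H_*^{G_k\times G_n}(X(k,n)),
\]
and let $\bU(k,n)$ be its graded dual, the equivariant cohomology with compact support. Let $x_{i,r}$ and $y_{j,r}$ be the weights of the diagonal torus $T$ on $V_i$ and $W_j$. Since $X(k,n)$ is a vector bundle over $X(k,0)$,
\begin{equation}\label{eq:thom}
\bB(k,n)=\bB(k,0)\otimes\CC[y]^{\rm sym},
\end{equation}
where the polynomials are symmetric in each colour. Let $\bU_0(k,n)\subset\bU(k,n)$ consist of the linear forms that factor through $y=0$.

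We need localization in the following form (cf.~\cite[Lemma~1]{Brion}). Let $X$ be a closed invariant subset of a representation, and consider the fixed locus of a central torus. Then the pushforward from the fixed locus becomes an isomorphism once the Euler class of the moving part of the representation is inverted. Indeed, the moving coordinates form a nowhere vanishing section on the complement, so this Euler class kills the homology of the complement.

A diagonal nilpotent matrix is zero, so the only $T$-fixed point of $X(k,n)$ is the origin. Each $\gamma\in\bB(k,n)$ thus determines a rational function $\cf(\gamma)$ by $\gamma=\cf(\gamma)[0]$. We normalize it as
\[
\rho(\gamma)=\Theta(k,n)\cf(\gamma),
\]
\begin{equation}\label{eq:theta}
\Theta(k,n)=\prod_{i,\ r\ne r'}(x_{i,r'}-x_{i,r})
\prod_{(j,r)\ne(j',r')}(y_{j',r'}-y_{j,r})^{\chi(\iota_j,\iota_{j'})}
\prod_{i,j,r,r'}(x_{i,r'}-y_{j,r})^{-\chi(\iota_j,\alpha_{i,1})}.
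\end{equation}
This is the Euler class of the moving part of $\bigoplus_i\End(V_i)+\End_\cH(J(n))-\mathrm{RHom}_\cH(J(n),V)$. It contains no factor for the equations \eqref{eq:rel} on $V$.

\subsection{The vertex operators}\label{sec:Y}
Write $V=V'\oplus V''$ and $W=W'\oplus W''$, and use primes for all associated objects. The scalars $\CC^\times$ acting on $V'\oplus W'$ have fixed locus $\oplus:X'\times X''\hookrightarrow X$. Let $\delta=\prod(u'-u'')$, where $u'$ runs over the primed and $u''$ over the doubly primed weights $x,y$. For $\gamma\in\bB(k,n)$, restricted to the block diagonal group, put
\[
\Delta\gamma=\frac{\Theta}{\Theta'\,\Theta''}\;(\oplus_*)^{-1}\gamma\ \in\ (\bB'\otimes\bB'')[\delta^{-1}].
\]
The scalars act trivially on $X'$. Restriction along the multiplication map $\CC^\times\times G_{k'}\times G_{n'}\to G_{k'}\times G_{n'}$ therefore gives a map $\bB'\to\bB'[z]$, which shifts every $u'$ to $u'+z$. Apply it to $\Delta\gamma$ and expand in $z^{-1}$, obtaining $\Delta_z\gamma\in(\bB'\otimes\bB'')((z^{-1}))$. For $a\in\bU'$ and $b\in\bU''$ we define $Y(a,z)b\in\bU(k,n)[[z^{\pm1}]]$ by
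\begin{equation}\label{eq:Y}
\langle Y(a,z)b,\gamma\rangle=\langle a\otimes b,\Delta_z\gamma\rangle .
\end{equation}
If all $c_i=1$, then $X$ is a vector space and $(\oplus_*)^{-1}$ is restriction divided by the Euler class of the normal bundle. In that case \eqref{eq:Y} is Joyce's formula.

\subsection{Nesting}\label{sec:nest}
We want to identify the complex $V\to J(n)$ with its sum with $J_j\to J_j$. Let $V^+,W^+$ have dimension vectors $k^+=k+d^j$ and $n^+_i=n_i+\delta_{ij}$, and let $y_*$ be the weight of the last line of $W_j^+$. The last row of $\Qt_j$ defines a homomorphism $V^+\to J_j$. Let $U\subset X(k^+,n^+)$ be the open set where it is onto. Fix an identification of graded spaces $V^+=V\oplus J_j$, and let $U_1\subset U$ be the subset where the homomorphism is the projection.

The group $G_{k^+}\times G_n\times\CC^\times$ preserves $U$ and is transitive on graded surjections $V^+\to J_j$. The stabilizer of the projection is $K=G_k\times G_n\times\CC^\times$, up to a unipotent radical. So the equivariant homology of $U$ is $H_*^K(U_1)$. By Lemma~\ref{lem:J}, passing to the kernel makes $U_1$ a vector bundle over $X(k,n)$, with fiber $Z(V)\oplus\bigoplus_i\Hom((J_j)_i,W_i)$. Restricting to $U$ and undoing the pullback to this bundle gives a homogeneous map
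\[
\res_j:\bB(k^+,n^+)\to\bB(k,n)[y_*],
\]
which is linear over symmetric polynomials in $(y,y_*)$. Its transpose is a map $\res_j^t:\bU(k,n)\to\bU(k^+,n^+)[[y_*]]$. Define
\begin{equation}\label{eq:L}
\bL=\bigoplus_{k,n}\bU(k,n)\Big/\big(\text{coefficients of }\res_j^t(a)-a\big).
\end{equation}
This is analogous to the treatment of acyclic complexes in Bridgeland's Hall algebra \cite{Bri}.

The same construction applies to the projective varieties. There are two kinds of embeddings,
\[
\P(k,n)\to\P(k,n^+),\ \ V\mapsto V\oplus0,\qquad\quad
\P(k,n)\to\P(k^+,n^+),\ \ V\mapsto V\oplus J_j .
\]
Each image has an open neighbourhood that fibers over it in affine spaces: the submodules that project injectively to $J(n)$, respectively onto $J_j$. The Thom isomorphism followed by extension by zero gives Gysin maps on $H^*(\P)$. Any two of them commute, since both composites come from the same open set and the same fibration.

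\begin{prop}\label{prop:proj}
The direct limit over $n'$ of $H^*(\P(k,n+n'))$, under maps of the first kind, is $\bU_0(k,n)$. The maps of the second kind induce $\res_j^t|_{y_*=0}:\bU_0(k,n)\to\bU_0(k^+,n^+)$.
\end{prop}
\begin{proof}
By \eqref{eq:thom}, $\bU_0(k,n)$ is the graded dual of $H_*^{G_k}(X(k,n+n'))$ for every $n'$. Restriction to the stable set maps this group to $H_*(\P(k,n+n'))$, compatibly with maps of the first kind. At an unstable point some $\Qt_i$ is not injective, so the unstable set has codimension at least $\min_i(n_i'-k_i+1)$. Hence restriction is an isomorphism in a range of degrees, counted from the top, that grows without bound. For the second claim, note that a point of $U_1$ is stable exactly when its image in $X(k,n)$ is.
\end{proof}

\begin{thm}\label{thm:main}
\begin{enumerate}[(i)]
\item The natural map
\[
\bigoplus_{m\in\ZZ^I}\ \varinjlim_{n,n'}H^*\Big(\P\big(m+\textstyle\sum_jn_jd^j,\ n+n'\big)\Big)\longrightarrow\bL
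\]
is an isomorphism.
\item The operation \eqref{eq:Y} descends to $\bL$ and makes it a vertex algebra isomorphic to $\bA$. In the main example, $\bL\cong L_\ell(\g)$, and the summands in (i) are its weight spaces.
\item $\bigoplus_k\bU(k,0)$ embeds in $\bL$ as the subalgebra generated by the $e_i$.
\end{enumerate}
\end{thm}

\section{Calculation of the vertex algebra}\label{sec:calc}
\subsection{The example of $\mathfrak{sl}_2$ at $\ell=2$}
Take one vertex, $c=2$ and $n=0$, so that $X(k,0)=\{\Phi^2=0\}$. We shall see that the functions $\rho(\gamma)$ are the correlation functions of $e(x_1)\cdots e(x_k)$.

For $k=2$, $X$ is a quadric cone. It is resolved by $T^*\PP^1$, which has two fixed points, each with weights $\pm(x_1-x_2)$. Therefore
\[
\rho([X])=2,\qquad\rho([0])=-(x_1-x_2)^2 .
\]
The same multiplicity $2$ appears in the spin $1$ $R$-matrix computation of \cite{BZJ}. At $\ell=1$ only the class $[0]$ exists, which expresses $e(x)^2=0$. At $\ell=2$ the class of the cone makes $e(x)^2$ nonzero.

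For $k=3$, $X$ is resolved by $T^*\PP^2$, and summing over its three fixed points gives
\[
\rho([X])=-(x_1-x_2)^2-(x_1-x_3)^2-(x_2-x_3)^2 .
\]
This vanishes at $x_1=x_2=x_3$, as the level $2$ relation $e(x)^3=0$ requires.

\subsection{Specialization}
Return to the general case. Rescaling $\Phi_i$ by $\tau^{1/c_i}$ trivializes the family $X^\tau$ over $(0,1]$. The homology of the total space over $(0,1)$ has boundary maps $\partial_0,\partial_1$ to the homology of the two end fibers, and $\partial_1$ is an isomorphism. Put $\spe=-\partial_0\partial_1^{-1}$, which is the identity for a constant family. Boundary maps commute with closed pushforward, open restriction, pullback to vector bundles and change of group. So $\spe$ commutes with these operations when they are performed on the whole family.

The fiber $X^1(k,n)$ is smooth. Its components $X^1_\beta$ are indexed by the dimensions $\beta_p$ of the eigenspaces $V_p$. Each is a vector bundle over $G_k/\prod_pGL(V_p)$, whose fiber consists of the representations of $\Gt$ and the maps $\Qt$. Let $\iota(n)=\sum_jn_j\iota_j$. For $\psi\in\bV^*_\beta$ define
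\[
\cl\psi=\spe\big(\psi(P)\cap[X^1_{\beta+\iota(n)}]\big)\in\bB(k,n),\qquad
P_{p,m}=m!\,\ch_m\Big(V_p-\sum_j(\iota_j)_pW_j\Big).
\]
It is zero if $X^1(k,n)$ has no such component.

\begin{prop}\label{prop:cl}
One has $\res_j\cl\psi=\cl\psi$, and
\begin{equation}\label{eq:corr}
\rho(\cl\psi)=\Big\langle\psi,\ \prod_{i,r}e_i(x_{i,r})\prod_{j,r}\eta_j(y_{j,r})\,\vac\Big\rangle .
\end{equation}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:J}, the construction of $\res_j$ can be carried out over all of $[0,1]$, so $\res_j$ commutes with $\spe$. At $\tau=1$ it sends the fundamental class of $X^1_{\beta+\iota(n^+)}$ to that of $X^1_{\beta+\iota(n)}$. On $U_1$, the quotient $V_p^+/V_p$ is a sum of $(\iota_j)_p$ copies of the last line of $W^+_j$, so $P_{p,m}$ is unchanged. This proves the first claim.

A $T$-fixed point of $X^1$ has $B=0$, $\Qt=0$ and $\Phi$ diagonal. It is given by an assignment $\sigma$ of a slot of colour $i$ to each variable $x_{i,r}$. The tangent weights there are:
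\begin{itemize}
\item $x'-x$ for each ordered pair of variables of the same colour with $\sigma(x)\ne\sigma(x')$;
\item $x'-x$ for each arrow $\sigma(x)\to\sigma(x')$ of $\Gt$;
\item $y-x$ for each pair of the same colour.
\end{itemize}
Every fixed point specializes to the origin. By the localization formula on the smooth variety $X^1$, $\cf(\cl\psi)$ is the sum, over the $\sigma$ in $X^1_{\beta+\iota(n)}$, of $\psi(P)$ divided by the product of these weights. After multiplication by \eqref{eq:theta}, the term of $\sigma$ is the right side of \eqref{eq:FK}, with $\beta_r=\alpha_{\sigma(x)}$ for a variable $x$ and $\beta_r=-\iota_j$ for a variable $y_{j,r}$. The sum over $\sigma$ is \eqref{eq:corr}.
\end{proof}

\subsection{Jordan strata}
Let $\mu=(\mu^i)$ be a tuple of partitions of the $k_i$. Attach a variable $t_r$ to each part. For a function of the $x$, symmetric in each colour, let $\ev_\mu$ be the substitution that sets $b$ variables of colour $i$ equal to $t_r$, for each part $r$ of colour $i$ and size $b$. Let $S_\mu$ be the ring of polynomials in the $t_r$ that are symmetric in parts of equal colour and size.

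Call $\mu$ {\em admissible}\/ if the parts of $\mu^i$ are at most $c_i$. In that case, for a part $r$ as above, put $\beta_r=\alpha_{i,1}+\cdots+\alpha_{i,b}$, and set
\[
\beta_\mu=\sum_r\beta_r,\qquad D_\mu=\prod_{r\ne r'}(t_{r'}-t_r)^{\chi(\beta_r,\beta_{r'})} .
\]
The degree of $D_\mu$ is $\chi(\beta_\mu,\beta_\mu)-|k|$. We give a class in $H_{2d}^{G_k}(X(k,0))$ the degree $\dim G_k-|k|-d$, so that $\rho$ preserves degrees.

\begin{prop}\label{prop:jordan}
The graded space $\bB(k,0)$ has the same Hilbert series as $\bigoplus_{\mu\ \rm admissible}D_\mu S_\mu$. The map $\cl:\bigoplus_\beta\bV^*_\beta\to\bB(k,0)$ is onto, and $\rho$ is injective on every $\bB(k,n)$.
\end{prop}
\begin{proof}
Stratify $X(k,0)$ by the Jordan types $\mu^i$ of the $\Phi_i$. On the stratum $\mu$,
\[
(\beta_\mu)_{i,s}=\dim\Ker\Phi_i^s-\dim\Ker\Phi_i^{s-1}.
\]
If two nilpotent operators have such kernel increments $(g_m)$ and $(g'_m)$, their intertwiners form a space of dimension $\sum_mg_mg'_m$. So the centralizer of $\Phi$ has dimension $\sum_p(\beta_\mu)_p^2$. Applying the same fact to $\Phi_i^{c_i/c_a}$ and $\Phi_j^{c_j/c_a}$, the solutions $B$ of \eqref{eq:rel} form a space of dimension $\sum_{p\to p'}(\beta_\mu)_p(\beta_\mu)_{p'}$. The stratum is therefore a vector bundle over a $G_k$-orbit, and has dimension $\dim G_k-\chi(\beta_\mu,\beta_\mu)$.

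The reductive part of the centralizer is a product of general linear groups, whose ranks are the multiplicities of the parts. Its classifying space has cohomology $S_\mu$. So the equivariant homology of the stratum has the Hilbert series of $D_\mu S_\mu$. It is even, hence the long exact sequences split. This proves the first claim.

Now let $\mu$ be admissible and $\psi\in\bV^*_{\beta_\mu}$. By Prop.~\ref{prop:cl}, $F_\psi=\rho(\cl\psi)$ is a sum of terms \eqref{eq:FK} indexed by assignments $\sigma$. No term has a pole between variables of the same colour, so $\ev_\nu F_\psi$ is defined for all $\nu$. A term survives $\ev_\nu$ only if the variables in each part of $\nu$ occupy distinct slots. In that case the $m$ largest parts of $\nu^i$ have total size at most
\[
\sum_s\min\big(m,(\beta_\mu)_{i,s}\big)=\mu^i_1+\cdots+\mu^i_m .
\]
Thus $\ev_\nu F_\psi=0$ unless $\nu^i\le\mu^i$ in dominance order for all $i$. For $\nu=\mu$ all these bounds are attained, which forces each part of size $b$ to occupy the slots $1,\ldots,b$. Hence
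\[
\ev_\mu F_\psi=\Big(\prod_{\text{parts}}b!\Big)\,D_\mu\,\psi(P),\qquad P_{p,m}=\sum_r(\beta_r)_p\,t_r^m .
\]
Here $P_{(i,s),m}$ is the power sum of the $t_r$ of colour $i$ and size at least $s$. These power sums generate $S_\mu$.

Choose a graded subspace $E_\mu\subset\bV^*_{\beta_\mu}$ that $\psi\mapsto\psi(P)$ maps isomorphically onto $S_\mu$. Then $\rho\circ\cl$ is injective on $\bigoplus_\mu E_\mu$: given a nonzero element, apply $\ev_\mu$ for a maximal $\mu$ with nonzero component. Its image has the Hilbert series of $\bigoplus D_\mu S_\mu$, which is that of $\bB(k,0)$. So $\cl:\bigoplus E_\mu\to\bB(k,0)$ is bijective, and $\rho$ is injective on $\bB(k,0)$. For general $n$, under \eqref{eq:thom} the map $\rho$ is $\rho\otimes1$ times a fixed nonzero rational function, so it is again injective.
\end{proof}

\subsection{The limit}
It remains to see that the variables $y$ contribute nothing new to $\bL$.

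\begin{lem}\label{lem:span}
$\bL$ is spanned by the images of the $\bU_0(k,n)$.
\end{lem}
\begin{proof}
A linear form on $\bL$ is a family $\gamma(k,n)$ of formal sums of homogeneous classes with $\res_j\gamma(k^+,n^+)=\gamma(k,n)$. Suppose it is nonzero but vanishes on all $\bU_0(k,n)$. Expand in $y$ using \eqref{eq:thom}. Let $D>0$ be the lowest $y$-degree that occurs in any $\gamma(k,n)$, and $\gamma_D(k,n)$ the part of that degree.

Let $\res_j^0:\bB(k^+,0)\to\bB(k,0)$ be $\res_j$ at $y=y_*=0$. Since $\res_j$ is linear over symmetric polynomials, taking parts of degree $D$ gives
\[
(\res_j^0\otimes1)\,\gamma_D(k^+,n^+)=\gamma_D(k,n).
\]
The left side is symmetric in $y_{j,1},\ldots,y_{j,n_j},y_*$, and the right side does not involve $y_*$. So $\gamma_D(k,n)$ involves no $y_{j,r}$. This holds for all $j$, so $\gamma_D=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
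Define $\pi:\bU(k,n)\to\bV$ by $\langle\psi,\pi a\rangle=\langle a,\cl\psi\rangle$. This makes sense because $\cl$ is homogeneous on each $\bV_\beta^*$ and only finitely many $\beta$ contribute. By the first claim of Prop.~\ref{prop:cl}, $\pi$ factors through $\bL$.

{\em Injectivity.} At $y=0$, the class $\cl\psi\in\bB(k,n)$ becomes the class in $\bB(k,0)$ of the same polynomial $\psi$, viewed in $\bV^*_{\beta+\iota(n)}$. These classes span by Prop.~\ref{prop:jordan}, so $\pi$ is injective on each $\bU_0(k,n)$. Different values of $m=k-\sum n_jd^j$ go to different sums of sectors $\bV_\beta$. Hence the composite
\[
\bigoplus_m\varinjlim_n\bU_0\big(m+\textstyle\sum_jn_jd^j,\,n\big)\longrightarrow\bL\xrightarrow{\ \pi\ }\bV
\]
is injective. The first arrow is onto by Lemma~\ref{lem:span}. So it is an isomorphism, and $\pi$ is injective on $\bL$. With Prop.~\ref{prop:proj}, this proves (i).

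{\em Image.} Choose an ordering $u_1,u_2,\ldots$ of the variables $x,y$, and a Laurent monomial in them. Let $a\in\bU(k,n)$ send $\gamma$ to the coefficient of this monomial in the expansion of $\rho(\gamma)$ in $|u_1|>|u_2|>\cdots$. Since $\rho$ is injective and the graded pieces are finite-dimensional, such forms span $\bU(k,n)$. By \eqref{eq:corr}, $\pi a$ is the coefficient of the same monomial in the ordered product of the fields $e_i(x),\eta_j(y)$ applied to $\vac$. So $\pi(\bL)=\bA$ by Lemma~\ref{lem:A}. Taking $n=0$ gives (iii).

{\em Vertex operators.} The inclusion of the origin factors through $X'\times X''$, so $\cf(\gamma)=(\cf\otimes\cf)((\oplus_*)^{-1}\gamma)$. Therefore $(\rho\otimes\rho)(\Delta_z\gamma)$ is the expansion at $z=\infty$ of $\rho(\gamma)(u'+z,u'')$. Let $\mathcal O'(u')$ and $\mathcal O''(u'')$ be ordered products of the fields $e_i,\eta_j$. By associativity in $\bV$ and \eqref{eq:corr},
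\[
\big\langle\psi,\ Y(\mathcal O'(u')\vac,z)\,\mathcal O''(u'')\vac\big\rangle
\]
is the expansion of $\rho(\cl\psi)(u'+z,u'')$, first at $z=\infty$ and then in the chosen orders of the $u'$ and the $u''$. Taking coefficients gives $\pi(Y(a,z)b)=Y(\pi a,z)\pi b$ for forms $a,b$ as in the previous paragraph, hence for all $a,b$. Since $\pi:\bL\to\bA$ is bijective, (ii) follows.
\end{proof}

By \eqref{eq:corr}, the conformal weight on $\bU(k,n)$ is a constant minus half the cohomological degree. So the Betti numbers of the varieties $\P$, suitably shifted and read downwards, converge to the weight multiplicities of $L_\ell(\g)$. The Jordan strata compute them.

\begin{cor}
In the main example, the summand of $L_\ell(\g)$ indexed by $m\in\ZZ^I$ has character
\[
\frac1{(q)_\infty^{|I|}}\ \sum_\beta\ \frac{q^{\chi(\beta,\beta)}}{\prod_i\prod_{s<c_i}(q)_{\beta_{i,s}-\beta_{i,s+1}}}\ ,\qquad(q)_b=\prod_{r=1}^b(1-q^r),
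\]
summed over $\beta\in\Lambda$ with $\beta_{i,1}\ge\cdots\ge\beta_{i,c_i}$ and $\sum_s\beta_{i,s}=m_i$.
\end{cor}
\begin{proof}
The space $\pi(\bU_0(k,n))$ is dual to $\bigoplus E_\mu$, with $E_\mu$ placed in the sector $\beta=\beta_\mu-\iota(n)$. A part $s<c_i$ of $\mu^i$ has multiplicity $\beta_{i,s}-\beta_{i,s+1}$. For fixed $\beta$, the multiplicity of the part $c_i$ tends to infinity with $n$.
\end{proof}

\begin{rmk}
This formula is known. It was conjectured in \cite{KNS} and proved with quasi-particle bases in \cite{Geo,BKP}.
\end{rmk}

\section{Mixed spins}\label{sec:mixed}
We stay with the main example. Let $N$ be a finite list of pairs $(i,b)$ with $1\le b\le c_i$. For each pair, add to the data of $X^\tau(k,n)$ a covector $\xi\in V_i^*$ with
\begin{equation}\label{eq:xi}
\xi\prod_{s\le b}\big(\Phi_i-\tau^{1/c_i}\zeta_{c_i,s}\big)=0 .
\end{equation}
At $\tau=0$ this reads $\xi\Phi_i^b=0$, which for $\mathfrak{sl}_2$ describes a site of spin $\frac b2$ \cite{YZ}. Set
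\[
\omega(\beta)=\sum_{(i,b)\in N}\ \sum_{s\le b}\beta_{i,s},
\]
and multiply $\Theta$ by $\prod_{j,r}(-y_{j,r})^{\omega(\iota_j)}$. In sec.~\ref{sec:Y}, attach the covectors to the second summand, and include the weights $u'$ among the factors of $\delta$. Define $\bL(N)$ by \eqref{eq:L}.

Let $\bV_\omega$ be the $\bV$-module with underlying space $\bV$ on which $e^\beta$ acts by $(-z)^{-\omega(\beta)}Y(e^\beta,z)$. Up to a sign automorphism, it is the module of the coset $\Lambda-\omega$. Let $v_0\in\bV_\omega$ be the vector $\vac$.

\begin{thm}\label{thm:mod}
\begin{enumerate}[(i)]
\item Formula \eqref{eq:Y} makes $\bL(N)$ a module over $\bL=L_\ell(\g)$, isomorphic to the submodule $\bA v_0\subset\bV_\omega$.
\item Let $L$ be any irreducible integrable highest weight module of level $\ell$. Let $-\sum\lambda_i\varpi_i$ be the lowest weight of its top $\g$-module, written in fundamental weights, and take $N=\{(i,\lambda_i):\lambda_i>0\}$. Then $L$ is a direct summand of $\bL(N)$. For $\g=\mathfrak{sl}_2$, $L=\bL(N)$.
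\end{enumerate}
\end{thm}
\begin{proof}
The proof of Theorem~\ref{thm:main} gives (i), with the following three changes.

In sec.~\ref{sec:nest}, the fiber of $U_1$ now includes the extensions of each $\xi$ to $V_i^+$. Equation \eqref{eq:xi} is linear in these extensions and the off-diagonal blocks together. Since $(J_j)_i$ is free over $R_i$, the inclusion $V_i\subset V_i^+$ splits over $R_i$. So extensions always exist, and they form an affine space of dimension $b$ times the rank of $(J_j)_i$. Thus $U_1$ is still a vector bundle, and $\res_j$ is defined.

In Prop.~\ref{prop:cl}, at $\tau=1$ the covector $\xi$ is supported on the slots $s\le b$. Each variable $x$ therefore contributes $\omega(\alpha_{\sigma(x)})$ further tangent weights $-x$. With the new factor in $\Theta$, this multiplies \eqref{eq:FK} by $\prod_r(-u_r)^{-\omega(\beta_r)}$. So \eqref{eq:corr} holds with $v_0$ in place of $\vac$.

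In Prop.~\ref{prop:jordan}, the stratum $\mu$ acquires an additional vector bundle of rank $\omega(\beta_\mu)$. Correspondingly, $D_\mu$ is replaced by
\begin{equation}\label{eq:DN}
D_\mu^N=D_\mu\prod_r(-t_r)^{-\omega(\beta_r)},
\end{equation}
whose degree is lower by the same amount.

The remaining steps are unchanged, using associativity in $\bV_\omega$. Part (ii) is proved in Appendix~\ref{app}.
\end{proof}

\appendix
\section{Irreducible summands of $\bL(N)$}\label{app}
Take $L$ and $N$ as in Theorem~\ref{thm:mod}(ii); note that $\lambda_i\le\ell\le c_i$. Let $v_1\in L$ be a lowest weight vector of the top $\g$-module, and put $v=(v_0,v_1)\in\bV_\omega\oplus L$. We show that the projection $\bA v\to\bA v_0$ is injective. Then $L$ is a quotient of $\bA v_0$, hence a summand by complete reducibility. For $\mathfrak{sl}_2$ one has $f(0)v_0=e(1)v_0=0$. So $\bA v_0$ is an integrable highest weight module for a suitable Borel subalgebra, and it is irreducible.

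The vector $v$ satisfies
\begin{equation}\label{eq:v}
h_i(m)v=-\delta_{m,0}\lambda_iv\quad(m\ge0),\qquad
t^{\min(b,\lambda_i)}e_i(t)^bv\ \text{ is regular at }t=0 .
\end{equation}
For $v_0$ the second condition follows from \eqref{eq:power}. For $v_1$ it holds because $e_i(m)v_1=0$ for $m>0$ and $e_i(0)^{\lambda_i+1}v_1=0$. Let $\cE$ be the associative algebra generated by the modes $e_i(m)$.

\begin{lem}\label{lem:gordon}
The projection $\cE v\to\cE v_0$ is injective.
\end{lem}
\begin{proof}
We use the filtration argument of \cite{FS}. Fix $k$, and let $\mathcal K$ be the graded space of correlation functions of $\prod e_i(x_{i,r})v$. It contains those of $v_0$, whose Hilbert series is that of $\bigoplus D^N_\mu S_\mu$. It suffices to bound the Hilbert series of $\mathcal K$ by the same series. The two spaces are then equal, so every element of $\cE$ that kills $v_0$ kills $v$.

A function $F\in\mathcal K$ is symmetric in each colour, and has poles only at $x=0$ and between different colours. The function $\ev_\mu F$ is a correlation function of the fields $e_i(t_r)^b$, so it vanishes unless $\mu$ is admissible. By \eqref{eq:v}, its pole at $t_r=0$ has order at most $\omega(\beta_r)$. By \eqref{eq:power}, its pole between parts of different colours has order at most the largest number of arrows of $\Gt$ between two sets of slots of the given sizes. This maximum is attained by initial segments, and equals $-(\beta_r,\beta_{r'})$.

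Order the tuples of partitions lexicographically, and suppose $\ev_\nu F=0$ for all $\nu>\mu$. Let $b_1\ge b_2\ge\cdots$ be the parts of $\mu^i$. Specialize the other colours according to $\mu$, and also the first $r-1$ parts of colour $i$. The result vanishes when $b_r+1$ of the remaining variables coincide, since that is a specialization of some type $\nu>\mu$. Its first derivatives in these variables vanish there too, because they are equal by symmetry and sum to zero. After specializing the $r$-th part, it is therefore divisible by $(x-t_r)^2$ for each remaining $x$. So $\ev_\mu F$ vanishes to order $2b_{r'}=(\beta_r,\beta_{r'})$ at $t_r=t_{r'}$, for all $r'>r$.

Altogether $\ev_\mu F\in D_\mu^NS_\mu$. For the smallest $\mu$, the map $\ev_\mu$ is the identity. So $\mathcal K$ has a finite filtration whose quotients embed in the spaces $D^N_\mu S_\mu$.
\end{proof}

For $\theta\in\bigoplus\ZZ h_i$, the vector $e^\theta$ lies in $\bA$. On an integrable module of level $\ell$ it acts by the Frenkel--Kac formula \cite{FK,Kac}
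\begin{equation}\label{eq:T}
Y(e^\theta,z)=\exp\Big(\sum_{m>0}\frac{\theta(-m)}mz^m\Big)\,T_\theta\,z^{\theta(0)}\exp\Big(-\sum_{m>0}\frac{\theta(m)}mz^{-m}\Big).
\end{equation}
The $T_\theta$ are the translation operators of the affine Weyl group. They are invertible, they commute with module maps and with the $h_i(m)$ for $m\ne0$, and they satisfy
\[
T_\theta T_{\theta'}=\pm T_{\theta+\theta'},\qquad T_\theta\,e_i(x)\,T_\theta^{-1}=\pm x^{-(\theta,\alpha_{i,1})}e_i(x).
\]

\begin{lem}\label{lem:T}
For each $w\in\bA v$ there is $\theta$ with $T_\theta w\in\cE v$.
\end{lem}
\begin{proof}
Let $\theta=\sum_r\theta_r$, with each $\theta_r$ one of the $h_i$. Since $Y(e^{h_i},t)=e_i(t)^{c_i}/c_i!$, the coefficients of $\prod_rY(e^{\theta_r},t_r)v$ lie in $\cE v$. By \eqref{eq:v} and \eqref{eq:T}, this product is a nonzero scalar series times
\[
T_\theta\exp\Big(\sum_{r,\,m>0}\theta_r(-m)\,t_r^m/m\Big)v .
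\]
A linear form that kills $\cE v$ therefore kills this expression, so its coefficients lie in $\cE v$. The constant term gives $T_\theta v\in\cE v$, and hence $T_\theta\cE v\subset\cE v$ for all $\theta\ge0$. The first $m$ power sums of $m$ or more variables are algebraically independent. So for any polynomial $S$ in the $h_i(-m)$, we get $T_\theta Sv\in\cE v$ once all coordinates of $\theta$ are large.

By Lemma~\ref{lem:A}, formula \eqref{eq:T} and the commutation relations, $w$ is a finite sum of vectors $T_{\theta'}ESv$ with $E\in\cE$. The $T_\theta$ normalize $\cE$, so $T_\theta w\in\cE v$ for large $\theta$.
\end{proof}

If $w\in\bA v$ projects to zero in $\bA v_0$, then so does $T_\theta w$. By Lemmas~\ref{lem:gordon} and~\ref{lem:T}, $w=0$. This completes the proof of Theorem~\ref{thm:mod}.

\end{document}
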